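\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathcal V}
\newcommand{\J}{\mathcal J}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\cp}{\operatorname{cap}}

\title{\normalsize\bf PHASE TRANSITION FOR THE VACANT SET\\ OF AN ARBITRARY FINITE-RANGE RANDOM WALK}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random walk with finitely supported step distribution makes $uN^d$ steps on $(\Z/N\Z)^d$, $d\ge3$. Assuming only that its steps generate $\Z^d$, we prove that the unvisited sites undergo a sharp phase transition at a level $u_*\in(0,\infty)$. Above $u_*$ all components have polylogarithmic size. Below $u_*$ there is a giant component, and large components are locally unique after sprinkling. The level $u_*$ is the percolation threshold of the associated interlacements, whose transition is also shown to be sharp. This extends the theorems of Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira from the simple random walk to walks that may be non-reversible, have a drift, and respect no lattice symmetry. The proof does not use those theorems.
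\end{abstract}

\section{Introduction}

A walk that runs on a large torus for a time proportional to the volume misses a positive fraction of the sites. Benjamini and Sznitman \cite{BS} initiated the study of the connectivity of this set, and Sznitman \cite{Sz} constructed its local limit, the vacant set of random interlacements. For the simple random walk, Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira \cite{I,II,III} proved that both models have a sharp phase transition at the same level. Their proof uses the reversibility of the walk and the reflections and rotations of the lattice. We show that the result requires neither.

Throughout, $d\ge3$ and
\begin{equation}\label{mu}
\mu\text{ is a finitely supported probability measure whose support generates the group }\Z^d.
\end{equation}
For instance, $\mu$ may be uniform on the unit vectors $e_1,\dots,e_d$. Let $Z$ be the walk with step law $\mu$ on $\T=(\Z/N\Z)^d$, started from a uniform point, and let
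\[
\V^u_N=\T\setminus\{Z_n:0\le n\le uN^d\}.
\]
Write $P_x$ for the law of the walk $X$ on $\Z^d$ started at $x$. The vacant set $\V^u\subset\Z^d$ of the $\mu$-interlacements is determined by
\begin{equation}\label{RI}
\P[K\subset\V^u]=e^{-u\cp(K)},\qquad \cp(K)=\sum_{x\in K}P_x[X_n\notin K\text{ for all }n\ge1],
\end{equation}
for finite $K$. For $v<u$, the set $\V^u$ is the intersection of $\V^v$ with an independent copy of $\V^{u-v}$. Clusters are nearest-neighbor components. With $B_r=[-r,r]^d\cap\Z^d$, put
\[
\theta_r(u)=\P[0\lr\partial B_r\text{ in }\V^u],\qquad\theta=\lim_r\theta_r,\qquad u_*=\sup\{u:\theta(u)>0\}.
\]

\subsection{Main results}

Let $\mathcal C_1^u,\mathcal C_2^u$ be the two largest clusters of $\V^u_N$. Below, $c>0$ depends only on $\mu$, while $C$ may also depend on $u$ and $v$.

\begin{thm}\label{T1}
Under \eqref{mu}, one has $0<u_*<\infty$, and the following hold for all $t,N\ge1$.
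\begin{itemize}
\item[i)] If $u>u_*$, then $\P[|\mathcal C_1^u|\ge t]\le CN^de^{-t^c}$.
\item[ii)] If $0<v<u<u_*$, then with probability at least $1-CN^de^{-t^c}$ all clusters of $\V_N^u$ of diameter at least $t$ lie in one cluster of $\V^v_N$. Moreover, for every $\varepsilon>0$, with probability tending to one as $N\to\infty$,
\begin{equation}\label{dens}
\theta(u+)-\varepsilon\le N^{-d}|\mathcal C_1^u|\le N^{-d}\big(|\mathcal C_1^u|+|\mathcal C_2^u|\big)\le\theta(u)+\varepsilon .
\end{equation}
\end{itemize}
\end{thm}

The right limit $\theta(u+)$ is positive for $u<u_*$, and it equals $\theta(u)$ for all but countably many $u$. For the simple random walk $\theta$ is continuous on $[0,u_*)$ by \cite{Te}, so Theorem~\ref{T1} contains \cite[Theorem~1.1]{I}. The next result contains \cite[Theorem~1.2]{I}.

\begin{thm}\label{T2}
Under \eqref{mu}, the following hold for all $R\ge1$.
\begin{itemize}
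\item[i)] If $u>u_*$, then $\theta_R(u)\le Ce^{-R^c}$.
\item[ii)] If $0<v<u<u_*$, then with probability at least $1-Ce^{-R^c}$ the set $\V^u\cap B_R$ has a cluster of diameter at least $R/5$, and all its clusters of diameter at least $R/10$ are connected in $\V^v\cap B_{2R}$.
\end{itemize}
\end{thm}

\subsection{Earlier work and open questions}

For the simple random walk, $0<u_*<\infty$ was proved in \cite{Sz,SS}, and the torus was coupled to interlacements in \cite{TW,CT}. After \cite{I,II,III}, Goswami, Rodriguez and Shulzhenko \cite{GRS1,GRS2} removed the sprinkling from Theorem~\ref{T2},ii) and found the precise decay of connectivities, again for the simple random walk. Non-degeneracy of $u_*$ is known for other reversible walks \cite{DPR,CLN}. We know of no earlier sharpness result for a non-reversible walk. For Bernoulli percolation, supercritical sharpness without lattice symmetries was obtained in \cite{CMT,DERST}.

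Our results have limits. We do not treat unbounded steps, and for general $\mu$ we neither remove the sprinkling nor prove that $\theta$ is right-continuous. We also say nothing about $u=u_*$. In particular, we do not obtain analogues of the recent results on critical Bernoulli percolation in \cite{WY,Fe}.

\subsection{Critical parameters}

We work with the auxiliary threshold
\[
u_{**}=\sup\{u\ge0:\theta_r(u)\ge r^{-2d}\text{ for all large }r\},
\]
which clearly satisfies $u_*\le u_{**}$. We prove the subcritical estimates above $u_{**}$ and the supercritical ones below $u_{**}$. The equality $u_*=u_{**}$ then follows.

\subsection{Discussion of the proof}

As in \cite{DGRS,I}, we compare the model with finite-range ones. Here these are Poisson soups of paths of length $T$. There are four steps.

First, we cover the walk by a soup and a soup by the walk, exactly, in regions of volume up to $e^{T^c}$. The walk passes from one path of the soup to the next at a point where the two intersect. Because this point is random, the soft local times of \cite{PT} concentrate. The obstacle sets of \cite{III} are not needed.

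Second, the usual lower bound on connection probabilities uses reflections. We replace it by the bound $\exp(-|x-y|^\varepsilon)$, valid for every $\varepsilon>0$. It comes from iterating a two-arm estimate in the spirit of \cite{AKN,Ce}.

Third, if disconnection is not too unlikely, we interpolate between the interlacements and a soup of fixed length. The required comparison of pivotal events, of the type introduced in \cite{AG}, is a short consequence of the Harris and Efron--Stein inequalities. At fixed length we adapt \cite{DERST} to show that disconnection is very unlikely. Hence disconnection is very unlikely for the interlacements too, along a sequence of scales.

Finally, a merging argument based on \cite{BT} and a differential inequality give local uniqueness.

\subsection{Organization of the article}

Section~\ref{S2} fixes notation and reduces the theorems to four propositions. Section~\ref{S3} constructs the couplings, and Section~\ref{S4} proves connectivity estimates. Section~\ref{S5} treats soups of fixed length, Section~\ref{S6} contains the interpolation, and Section~\ref{S7} proves local uniqueness.

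Constants $c,C$ change from line to line and may depend on $\mu$ and on the levels under consideration. Exponents denoted by $c$ depend only on $\mu$. Levels stay in a bounded interval $[0,U]$. Radii are rounded to integers without mention.

\section{Notation and useful facts}\label{S2}

Distances are in the $\ell^\infty$-norm. We write $B_r(x)=x+B_r$, $K^{+r}$ for the $r$-neighborhood of $K$, and $\partial K$ for its inner boundary. A site $x$ is \emph{$r$-large} in $W$ if $x\lr\partial B_r(x)$ in $W$. Let $\kappa$ be the largest norm of a step.

\subsection{Basic properties of the walk}

Replacing $\mu$ by $(\delta_0+\mu)/2$ halves capacities. On the torus it multiplies time by a factor in $[2-\varepsilon,2+\varepsilon]$, except with probability $Ce^{-c(\varepsilon)N^d}$. Our statements tolerate such a change of level; for the upper bound in \eqref{dens}, note that $\theta$ is left-continuous. We therefore assume $\mu(0)\ge1/2$.

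By \eqref{mu}, the characteristic function of $\mu$ has modulus at most $1-c|\xi|^2$ on $[-\pi,\pi]^d$. Fourier inversion gives, for the transition probabilities,
\begin{equation}\label{hk}
p_n(x,y)\le Cn^{-d/2}\ \text{ on }\Z^d,\qquad |p_n(x,y)-N^{-d}|\le Cn^{-d/2}e^{-cn/N^2}\ \text{ on }\T.
\end{equation}
We also use Khasminskii's bound. Let $A=\sum_i\varphi_i(Y_i)$, where $Y$ is a Markov chain and $\varphi_i\ge0$. If $\E[\sum_{l\ge i}\varphi_l(Y_l)\mid Y_i]\le a$ for all $i$, then ordering the indices gives
\begin{equation}\label{khas}
\E[A^k]\le k!\,a^{k-1}\E[A],\qquad k\ge1.
\end{equation}

\subsection{Finite-range models}

A path $\gamma=(\gamma_0,\dots,\gamma_{n-1})$ has \emph{length} $n$ and weight $\lambda(\gamma)=\prod_i\mu(\gamma_{i+1}-\gamma_i)$. For each $i$ and $x$, the paths with $\gamma_i=x$ have total weight one. A \emph{soup} is a Poisson process of paths of bounded length, with some intensity $\nu$. Its vacant set is the complement of its trace.

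We write $\J^{n,f}$ for the trace of the soup of length $n$ with $\nu(\gamma)=f(\gamma_0)\lambda(\gamma)/n$, and $\V^{n,f}$ for its vacant set. For constant $f=u$, these soups are nested in $u$, with independent increments. Decomposing according to the last visit to $K$ gives
\[
\P[K\subset\V^{T,u}]=\exp\Big(-\frac uT\sum_{i<T}\sum_{x\in K}P_x[X_1,\dots,X_i\notin K]\Big)\xrightarrow[T\to\infty]{}e^{-u\cp(K)}.
\]
Thus $(\V^{T,v},\V^{T,u})$ converges locally in law to $(\V^v,\V^u)$. This also constructs the latter pair.

Each path is present in a soup independently, with probability $p_\gamma=1-e^{-\nu(\gamma)}$, so Harris' inequality applies. Let $E$ be a local event that is increasing in the vacant set, and let $\mathcal A$ be a family of paths. Condition on the paths outside $\mathcal A$. Let $h(t)$ be the probability of $E$ when the intensity on $\mathcal A$ is multiplied by $t$, and put $p=h(1)$. The Efron--Stein inequality and Russo's formula give
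\begin{equation}\label{ES}
p(1-p)\le\sum_{\gamma\in\mathcal A}p_\gamma(1-p_\gamma)\P[\gamma\text{ is pivotal for }E]\le-h'(1).
\end{equation}
The same bound at other values of $t$ reads $h(1-h)\le-th'$. Integrating it yields
\begin{equation}\label{thin}
h(1-s)\ge p+sp(1-p),\qquad 0\le s<1.
\end{equation}

\begin{lem}[Surgery]\label{surg}
Let $V$ be the vacant set of a soup, and let $B,\Lambda,\Delta$ be boxes with $B^{+1}\subset\Lambda\subset\Delta$. For deterministic sets $A,A',W_0$, let $E(W)=\{A\lr A'\text{ in }(W\cup W_0)\cap\Delta\}$. Let $p$, $p^+$, $p^-$ be the probabilities of $E(V)$, $E(V\cup B)$, $E(V\setminus B)$, given the paths that avoid $\Lambda$.
\begin{itemize}
\item[a)] Suppose $\P[y\lr y'\text{ in }V\cap\Lambda]\ge\tau$ for all $y,y'\in B^{+1}$. With $D=2|B^{+1}|^2/\tau$, one has $p^+\le Dp$ and $p^+-p\le2Dp(1-p)$.
\item[b)] Suppose $W_0=\emptyset$, the box $\Lambda$ does not meet both $A$ and $A'$, and $\P[B\nlr\partial\Lambda\text{ in }V]\ge q$. Then $1-p^-\le(1-p)/q$.
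\end{itemize}
\end{lem}

\begin{proof}
The events in the two hypotheses are independent of the conditioning.

For $y,y'\in B^{+1}$, let $F_{y,y'}$ be the increasing event that $y$ belongs to $A$ or is connected to it, and that $y'$ belongs to $A'$ or is connected to it. Considering the first and last visits of a path to $B$ shows that $E(V\cup B)\subset E(V)\cup\bigcup F_{y,y'}$. Since $F_{y,y'}\cap\{y\lr y'\text{ in }V\cap\Lambda\}\subset E(V)$, Harris' inequality bounds the conditional probability of $F_{y,y'}$ by $p/\tau$. Hence $p^+\le Dp$. Also $p^+-p\le\min(Dp,1-p)\le2Dp(1-p)$.

In b), a path from $A$ to $A'$ that visits $B$ must join $B$ to $\partial\Lambda$. So the decreasing events $E(V\setminus B)^c$ and $\{B\nlr\partial\Lambda\}$ together imply $E(V)^c$. Apply Harris' inequality.
\end{proof}

\subsection{Reduction to four propositions}

\begin{prop}[Coupling]\label{coup}
There is $c_0>0$ with the following property. Let $C\le T\le N$, $\delta=T^{-c_0}$, $0\le v\le u-2\delta$ and $B\subset\T$. One can couple the walk with the nested soups of length $T$ so that, with probability at least $1-C|B|e^{-T^{c_0}}$,
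\begin{equation}\label{sand}
\V^{T,v+\delta}\cap B\subset\V^v_N\quad\text{and}\quad\V^u_N\cap B\subset\V^{T,u-\delta}.
\end{equation}
The same holds for finite $B\subset\Z^d$ with $(\V^v,\V^u)$ in place of $(\V_N^v,\V_N^u)$.
\end{prop}

Each inclusion can be used on its own. We do so to \emph{transfer} bounds on monotone events between the models, changing the level by $\delta$.

\begin{prop}\label{nondeg}
$u_*>0$ and $u_{**}<\infty$.
\end{prop}

\begin{prop}\label{sub}
If $u>u_{**}$, then $\theta_R(u)\le Ce^{-R^c}$ for all $R\ge1$.
\end{prop}

Let $\mathcal D_R(W)$ be the event that every box of radius $R/10$ inside $B_R$ contains a site that is $R$-large in $W$. Let $\mathcal U_R(W,W')$ be the event that all sites of $B_R$ that are $(R/100)$-large in $W$ lie in one cluster of $W'\cap B_{5R}$. Put $\beta=1/(40d)$.

\begin{prop}\label{super}
If $0<v<u<u_{**}$ and $T=\lceil R^\beta\rceil$, then $\mathcal D_R(\V^{T,u})$ and $\mathcal U_R(\V^{T,u},\V^{T,v})$ have probability at least $1-Ce^{-R^c}$.
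\end{prop}

\begin{proof}[Proof of Theorems~\ref{T1} and~\ref{T2}]
Let $v<u<u_{**}$. The event $\mathcal U_R(W,W')$ is decreasing in $W$ and increasing in $W'$. By \eqref{sand}, Proposition~\ref{super} therefore holds for $(\V^u,\V^v)$, and for $(\V^u_N,\V^v_N)$ when $R\le N/100$.

If $\mathcal D_R$ and $\mathcal U_R$ occur for all large dyadic $R$, the clusters provided by $\mathcal U_R$ and $\mathcal U_{2R}$ share a site. So $\V^v$ percolates, and $u_*=u_{**}$. Propositions~\ref{nondeg} and~\ref{sub} now give $0<u_*<\infty$ and Theorem~\ref{T2},i). Transferring the latter to soups of length $\lceil\sqrt R\rceil$, and then to the torus, gives Theorem~\ref{T1},i) by a union bound. Here one uses that a cluster with $t$ sites has diameter at least $ct^{1/d}-1$.

Next, cover $B_R$ by translates of $B_r$, $r=R/10$, with centers at spacing $r/2$. If the translates of $\mathcal D_r$ and $\mathcal U_r$ all occur, the clusters of neighboring boxes share a site. This gives Theorem~\ref{T2},ii). Covering $\T$ in the same way, with $r=\min(t,N/100)$, gives the first claim of Theorem~\ref{T1},ii).

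For \eqref{dens}, fix $r$. The fraction of $r$-large sites in $\V^u_N$ tends to $\theta_r(u)$ in probability. Indeed, by Proposition~\ref{coup} it suffices to check this for soups of length $\lceil\sqrt N\rceil$ at levels $u+o(1)$, for which the variance of the fraction tends to zero. Letting $r\to\infty$ gives the upper bound.

For the lower bound, let $u<u'<u_*$. With high probability, one cluster $\mathcal C$ of $\V^u_N$ contains all clusters of $\V_N^{u'}$ of diameter at least $N/200$. Use the events $\mathcal D_R,\mathcal U_R$ around a site $x$, at levels $(u',u)$ and scales $R=2^jr\le N/100$. They show that the probability that $x$ is $r$-large in $\V_N^{u'}$ but not in $\mathcal C$ is at most $Ce^{-r^c}+o(1)$. By Markov's inequality, $|\mathcal C|\ge(\theta(u')-\varepsilon)N^d$ with high probability. Finally let $u'\downarrow u$.
\end{proof}

\section{Couplings}\label{S3}

Throughout this section $T$ is large, $b=\lceil T^{0.9}\rceil$ and $a=T^{-1.01}$. We call a quantity \emph{negligible} if it is at most $Ce^{-T^c}$.

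\subsection{Soft local times and concentration}

We use the following form of \cite[Section~4]{PT}. Let $Y_1,\dots,Y_M$ be random paths of a given length, adapted to a filtration $(\mathcal F_i)$. Suppose that $Y_i$ has density $g_i$ with respect to $\lambda$ given $\mathcal F_{i-1}$. Independently of everything else, take standard exponential variables $\xi_i$ and a Poisson process $\Pi'$ of intensity $\lambda\otimes dt$, $t>0$. Put $G_i=\sum_{j\le i}\xi_jg_j$ and $G=G_M$. Then
\begin{equation}\label{slt}
\Pi=\{(Y_i,G_i(Y_i)):i\le M\}\cup\{(z,t+G(z)):(z,t)\in\Pi'\}
\end{equation}
is a Poisson process of intensity $\lambda\otimes dt$, independent of $\mathcal F_0$. The case $M=1$ is \cite[Proposition~4.1]{PT}, and the general case follows by backward induction.

For paths $w,z$ of length $b$, let
\[
g(w,z)=b^{-2}\,|\{(s,t):w_s=z_t\}|.
\]
Note that $\sum_yg(y+w,z)=1$.

\begin{lem}\label{inter}
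If $w,z$ are independent walks of length $b$, then $\max_yg(y+w,z)\le T^{-1.25}$ except with negligible probability.
\end{lem}

\begin{proof}
Let $h(y)=\sum_{s,t<b}p_s(y,z_t)$. By \eqref{hk}, its mean is at most $\sum_{s,t<b}C(1+s\vee t)^{-3/2}\le CT^{0.45}$, wherever $z$ starts. It vanishes for all but $Cb^d$ values of $y$. So \eqref{khas} and a union bound give $\max_yh(y)\le T^{0.5}$, except with negligible probability. Given such a $z$, apply \eqref{khas} to the additive functional $b^2g(y+w,z)$ of $w$. It is at most $T^{0.55}$ for all $y$, except with negligible probability.
\end{proof}

\begin{lem}\label{conc}
Let $T\le N$ and $M\le CN^d/T$. Let $(Y_i)_{i\le M}$ be a walk on $\T$ whose independent increments consist of $T'\in[T/2,2T]$ steps of law $\mu$, and such that $Y_j=0$ for some $j$. Let $\psi_i\ge0$ be random functions on $\T$, independent of $Y$, whose total masses $\xi_i$ are independent standard exponentials. Suppose that $\P[\max\psi_i>\xi_iT^{-1.25}]$ is negligible, uniformly in $i$. Then, except with negligible probability,
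\[
\Big|\sum_i\psi_i(Y_i)-MN^{-d}\Big|\le a/2.
\]
\end{lem}

\begin{proof}
Call $i$ bad if $\xi_i>T^{0.05}$ or $\max\psi_i>\xi_iT^{-1.25}$. By \eqref{hk}, $\sum_i\max_y\P[Y_i=y]\le C$. So the bad indices make a contribution of negligible mean both to $\sum\psi_i(Y_i)$ and to $N^{-d}\sum\xi_i$, and we discard them. Also $N^{-d}|\sum\xi_i-M|\le T^{-1.05}$, except with negligible probability.

Now condition on the $\psi_i$, and treat the two sides of $j$ separately. Group the indices into blocks of $\lceil N^{2.1}/T\rceil$. Within a block, \eqref{khas} applies with the constant
\[
T^{-1.2}+CT^{0.05}\big(T^{-3/2}+N^{2.1-d}/T\big)\le CT^{-1.2}.
\]
In particular, the first block contributes at most $T^{-1.1}$, except with negligible probability. By \eqref{hk}, the other blocks of a given parity can be coupled to independent blocks with uniform starting points, with error $CN^de^{-cN^{0.1}}$. Their total mean is at most $CT^{-0.95}$. By Bernstein's inequality, a deviation of $T^{-1.05}$ from this mean has probability at most $2e^{-cT^{0.05}}$.
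\end{proof}

\subsection{Proof of Proposition~\ref{coup}}

All exceptional events below have probability at most $|B|$ times a negligible quantity.

\emph{Step 1: the walk covers a soup.} Given a level $w$, extract from the walk $M=\lceil(w/T+2a)N^d\rceil+1$ pieces of length $T$, separated by $b$ steps. Given the first $i$ pieces, the next one has density $\gamma\mapsto p_b(y_i,\gamma_0)$, where $y_i$ is the last site of piece $i$. Apply \eqref{slt}. Since $p_b\le CT^{-1.35}$, Lemma~\ref{conc} shows that $G\ge w/T$ on all paths starting in $B^{+\kappa T}$. The points of $\Pi$ below height $w/T$ that meet $B$ are then pieces of the walk. Hence $(w+CT^{-0.01})N^d$ steps of the walk cover $\J^{T,w}\cap B$.

\emph{Step 2: a soup covers the walk.} Let $M=\lceil vN^d/(T-2b)\rceil+1$ and $\alpha=MN^{-d}$. Independently of the walk, take $s_i$ uniform in $[T-b,T)$ and $t_i$ uniform in $[0,b)$, except that $t_1=0$. Put $\tau_0=0$ and $\tau_i=\tau_{i-1}+s_i-t_i$. Then $vN^d\le\tau_M\le MT$.

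For $1\le i\le M$, let $S_i$ be a path of length $3b$ with fresh increments, which passes through $Z_{\tau_i}$ at an index uniform in $[b,2b)$. Define a path $Y_i$ of length $T$ as follows. Between the indices $t_i$ and $s_i$ it follows the walk from time $\tau_{i-1}$ to time $\tau_i$. Before $t_i$ it follows $S_{i-1}$, and after $s_i$ it follows $S_i$. Thus
\begin{equation}\label{incl}
Z_{[0,vN^d]}\subset\bigcup_iY_i\subset Z_{[0,MT]}\cup\bigcup_iS_i.
\end{equation}

Let $\mathcal F_i$ be generated by $Y_1,\dots,Y_i$, $t_1,\dots,t_i$ and $s_1,\dots,s_{i-1}$. The increments of $Y_i$ are independent with law $\mu$ whatever the value of $s_i$, so $s_i$ is independent of $\mathcal F_i$. Therefore $Y_{i+1}$ has conditional density $z\mapsto g(W_i,z[0,b))$, where $W_i$ consists of the last $b$ sites of $Y_i$. The density of $Y_1$ is $N^{-d}$. Apply \eqref{slt}. We claim that
\begin{equation}\label{G}
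|G(z)-\alpha|\le a\quad\text{except with negligible probability,}
\end{equation}
both when $z=Y_j$ and when $z$ is an independent walk.

To see this, single out $\lceil T/2\rceil$ steps of the walk in the middle of each $Y_i$, and let $D_i$ be their total displacement. Condition on all other randomness. Seen from $z[0,b)$, the windows $W_i$ are then fixed shapes, translated by a walk with increments $D_i$ that is pinned at one index. The shapes of $W_i$ and $z[0,b)$ are independent. So Lemmas~\ref{inter} and~\ref{conc} give \eqref{G}.

Let $\J$ be the trace of the points of $\Pi$ below height $\alpha+a$. It has the law of $\J^{T,v_1}$, with $v_1\le v+CT^{-0.01}$. The event in \eqref{G} for $z=Y_j$ is translation invariant, and the expected number of $Y_j$ meeting $B$ is at most $C|B|$. A first moment bound therefore gives $Z_{[0,vN^d]}\cap B\subset\J$.

\emph{Step 3: covering the excess.} Apply \eqref{G} to the points of $\Pi'$ that meet $B$. It shows that the paths of $\J$ meeting $B$, other than the $Y_i$, come from points of $\Pi'$ below height $2a$. These points form a soup $\J_1$ of level $2Ta$, independent of the walk and the $S_i$.

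Now apply \eqref{slt} afresh to the $S_i$, with $\mathcal F_0$ generated by the walk. Given also the earlier $S_j$, the earlier $s_j$ and $t_1,\dots,t_i$, the time $\tau_i$ is uniform in a known interval of $b$ times. So $S_i$ has density $z\mapsto g(W_i',z[b,2b))$, where $W_i'$ is the walk on that interval. The proof of \eqref{G} shows that the new soft local time is at most $\alpha+a$ at every $S_j$ meeting $B$. These $S_j$ thus lie in a soup $\J_2$ of length $3b$ and level $3b(\alpha+a)\le CT^{-0.1}$, independent of the walk and of $\J_1$. By \eqref{incl},
\[
\J\cap B\subset Z_{[0,MT]}\cup\J_1\cup\J_2.
\]

\emph{Step 4: conclusion on the torus.} Let $\J_3$ be an independent copy of $\J^{T,u-\delta-v_1}$. The nested soups are obtained by adding the paths of $\J_3$ to those of $\J$. The soups $\J_1,\J_2,\J_3$ and the walk up to time $MT$ are independent. By \eqref{hk}, segments of the walk separated by $N^{2.1}$ steps are independent up to a negligible error. So Step~1 lets us cover the three soups on $B$ by three such later segments. The total time used is at most $(u-\delta+Cb^{-0.01})N^d$, which is below $uN^d$ if $c_0$ is small. This proves \eqref{sand}.

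\emph{Step 5: infinite volume.} Fix a finite set $B$, and let $N\to\infty$ and then $T\to\infty$. The separate inclusions in \eqref{sand} show that $\V^w_N\cap B$ converges in law to $\V^w\cap B$ for each $w$. Both inclusions in \eqref{sand} are then equalities on $B$ with probability tending to one, so the convergence holds jointly at the levels $v$ and $u$. Letting $N\to\infty$ in \eqref{sand} at fixed $T$ gives the last assertion. \qed

\subsection{A local change of length}

\begin{prop}\label{local}
Let $(n,n')$ be $(2T-2b,T)$ or $(T,2T+b)$. Let $f:\Z^d\to[0,U]$ be supported in $B_{T^2}(x)$, with Lipschitz constant at most $C/T^2$, and put $f'=f+T^{-c_0}1_{B_{2T^2}(x)}$. After decreasing $c_0$ if necessary, there is a coupling under which $\J^{n,f}\subset\J^{n',f'}$ with probability at least $1-Ce^{-T^{c_0}}$.
\end{prop}

\begin{proof}
Consider first $(2T-2b,T)$. Take a soup of paths $Y$ of length $T$ with starting intensity $f/n$. For each $Y$, choose $s\in[T-b,T)$ and $t\in[0,b)$ uniformly, and take a fresh path $Y'$ of length $T$ with $Y'_t=Y_s$. Follow $Y$ up to index $s$, then $Y'$ from index $t$, and keep the first $n$ sites. This produces the soup $\J^{n,f}$.

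Given the paths $Y$, the $Y'$ are independent, with densities as in Step~2. Apply \eqref{slt} to them, so that $\Pi$ is independent of the paths $Y$. By Mecke's formula, $G(Y')$ is the term coming from its own partner plus a compound Poisson sum of mean at most $(f(Y'_0)+C/T)/n$. By Lemma~\ref{inter}, all terms are at most $T^{-1.2}$ outside an event of negligible probability. Bernstein's inequality for Poisson sums and a union bound give $G(Y')\le f(Y'_0)/n+a$ for all $Y'$. So the $Y$ and the $Y'$ together lie in a soup of starting intensity $2f/n+a1_{B_{2T^2}(x)}\le f'/T$.

For $(T,2T+b)$, take the first $T$ and the last $T$ sites of each path of $\J^{n',f'}$. The first parts form a soup of starting intensity $f'/n'\ge f/(2T)$. Given them, the last parts are independent, with densities $p_{b+1}(y,\cdot)\le CT^{-1.35}$, where $y$ is the end of the first part. At a path starting from $y'\in\operatorname{supp}f$, their soft local time is a compound Poisson sum of mean at least
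\[
\big(f(y')+T^{-c_0}-C/T\big)/n'\ge f(y')/(2T)+a.
\]
By Bernstein's inequality it exceeds $f(y')/(2T)$ for all such $y'$, except with negligible probability. The last parts then contain an independent soup of starting intensity $f/(2T)$.
\end{proof}

\section{Connectivity estimates}\label{S4}

\subsection{Non-degeneracy}

We use the embeddings of R\'ath \cite[Section~3]{Ra}. In any dimension $D\ge2$, and for all $\ell,n\ge1$, there are at most $C_D^{2^n}$ collections of $2^n$ \emph{frames} (translates of $\partial B_{\ell-1}$) with two properties. First, every $*$-path from $\partial B_{6^n\ell-1}$ to $\partial B_{2\cdot6^n\ell}$ meets all frames of some collection. Second, seen from any frame of a collection, the others fall into groups of $2^j$ frames at distance at least $6^j\ell$, for $0\le j<n$.

\begin{proof}[Proof of Proposition~\ref{nondeg}]
Let $\mathsf G$ be the Green function. By \eqref{hk} and boundedness of the steps, $\mathsf G(x,y)\le C(1+|x-y|)^{-1/2}$. Take $D=d$ and $\ell=1$, so that a collection is a set $K$ of $2^n$ points. Then $\max_{x\in K}\sum_{y\in K}\mathsf G(y,x)\le C$, since $2<\sqrt6$. Summing the last-exit decomposition over starting points in $K$ gives $\cp(K)\ge c2^n$. The annulus is thus crossed in $\V^u$ with probability at most $(C_de^{-cu})^{2^n}$, whence $u_{**}<\infty$.

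For $u_*>0$, take $D=2$ and work in a coordinate plane. If $\mu$ has a drift, choose a plane on which some coordinate with non-zero drift vanishes. From a point of the plane at distance $\rho\ge\ell$, a frame is hit with probability at most $\varepsilon_\ell\ell/\rho$, where $\varepsilon_\ell\to0$. With a drift this holds because the probability is at most $Ce^{-c\rho}$. Without one, $\mathsf G(x,y)\asymp|x-y|^{2-d}$ at large distances \cite{Uc}. Comparing expected numbers of visits then gives the bound $C\ell/(\rho\log\ell)$ if $d=3$, and $C\ell/\rho^2$ if $d\ge4$.

So from any frame of a collection, the walk hits another one with probability at most $q=2\varepsilon_\ell$. In $\J^{T,u}$, the paths meeting the collection have total intensity at most $8\ell u2^n$. Let $S$ be the sum over these paths of the number of frames met. With $z=1/(2q)$,
\[
\P[S\ge2^n]\le z^{-2^n}\E[z^S]\le\big(z^{-1}e^{16\ell uz}\big)^{2^n}.
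\]
Choose $\ell$ large and then $u$ small. An occupied $*$-path then crosses the planar annulus with probability at most $2^{-2^n}$. This is uniform in $T$, so it holds for $\V^u$. By the Borel--Cantelli lemma, occupied $*$-circuits do not surround arbitrarily large boxes. By planar duality, $\V^u$ percolates.
\end{proof}

\subsection{One-arm estimates}

\begin{proof}[Proof of Proposition~\ref{sub}]
Let $u_{**}<u'<u$. There are arbitrarily large $r$ with $\theta_r(u')<r^{-2d}$. Put $T=\lfloor r/\kappa\rfloor$ and $\delta=T^{-c_0}$. In $\V^{T,u'+\delta}$, the event $\{B_r\lr\partial B_{3r}\}$ has probability at most $Cr^{-d}$, and its translates are independent at distance $10r$. A Peierls argument bounds the probability of $\{0\lr\partial B_R\}$ by $Ce^{-cR/r}$. Transferring back gives $\theta_R(u'+2\delta)\le e^{-R^c}$ for $r^2\le R\le r^4$.

In particular the starting assumption holds for $r^2$, at level $u'+2\delta$. Iterate. If the first $r$ is large, the total change of level is less than $u-u'$.
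\end{proof}

Write $\theta_r^T(w)=\P[0\lr\partial B_r\text{ in }\V^{T,w}]$, with $\theta_0^T=1$. Apply the OSSS inequality \cite{OSSS}, as in \cite{DRT}, to the algorithm that explores the clusters of $\partial B_j$, with $j$ uniform in $\{1,\dots,r\}$. A path is queried only if it meets $\partial B_j$ or neighbors a site connected to $\partial B_j$. This has probability at most $CTr^{-1}\sum_{i<r}\theta_i^T$. Together with the second inequality in \eqref{ES}, we get
\begin{equation}\label{osss}
\theta^T_r(1-\theta^T_r)\le\frac{CT}r\Big(\sum_{i<r}\theta_i^T\Big)\Big(-\frac{d\theta^T_r}{dw}\Big).
\end{equation}

\begin{lem}\label{arm}
If $u<u_{**}$, then $\theta_r(u)\ge(\log r)^{-C}$ for all large $r$.
\end{lem}

\begin{proof}
Let $u<w<w'<u_{**}$ and $T=\lceil(\log r)^{2/c_0}\rceil$. By transfer, $\theta_r^T(w')\ge r^{-2d}/2$. Integrate \eqref{osss} over $[w,w']$. Either $\theta_r^T(w)\ge1/2$, or $\sum_{i<r}\theta_i^T(w)\ge cr/(T\log r)$. The sum is at most $\sqrt r+1+r\theta^T_{\sqrt r}(w)$. So in both cases $\theta^T_{\sqrt r}(w)\ge c/(T\log r)$. Transfer back to level $u$.
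\end{proof}

\subsection{Connecting two points without symmetry}

\begin{prop}\label{glue}
Let $\alpha>0$ and $u<u_{**}$. For all large $g$ and all $x,y\in B_g$,
\[
\P\big[x\lr y\text{ in }\V^u\cap B_{\exp(g^\alpha)}\big]\ge\exp(-g^\alpha).
\]
\end{prop}

\begin{proof}
The claim holds for $\alpha=2$, since a given path of length $Cg$ is vacant with probability at least $e^{-Cg}$. Suppose that it holds for some $\alpha\le2$ and all $u<u_{**}$. We prove it for every $\alpha'\in(\alpha/(1+\alpha),\alpha)$, which suffices by iteration. Set
\[
h=\lceil g^{1/(1+\alpha)}\rceil,\quad L=\exp((2h)^\alpha),\quad r=\tfrac1{10}\exp(g^{\alpha'}),\quad T=\lceil g^{3/c_0}\rceil,\quad\Delta=B_{2r}.
\]
Fix a compact interval $I\subset(u,u_{**})$ of positive length, and let $V=\V^{T,w}$ with $w\in I$. By transfer, any two sites of $B_{h+1}(z)$ are connected in $V\cap B_L(z)$ with probability at least $1/(2L)$.

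Let $\mathcal N$ be the number of classes into which connectivity in $V\cap\Delta$ partitions $\partial\Delta$, occupied sites being singletons. It is increasing in the soup and at most $Cr^{d-1}$. Let $I_\gamma$ be $p_\gamma(1-p_\gamma)$ times the probability that $\mathcal N$ depends on the presence of $\gamma$. By Russo's formula, $\sum_\gamma I_\gamma\le w\,\frac d{dw}\E[\mathcal N]$. We can therefore fix $w\in I$ such that $\sum_\gamma I_\gamma\le Cr^{d-1}$.

For $z\in B_r$, let $A_z$ be the event that two distinct clusters of $V\cap\Delta$ meet both $B_h(z)$ and $\partial\Delta$. Condition on the paths avoiding $B_L(z)$. This determines $V$ outside $\Lambda'=B_{L+\kappa T}(z)$. For each site adjacent to $\Lambda'$ that is connected to $\partial\Delta$ in $V\setminus\Lambda'$, choose one site of $\partial\Delta$ to which it is connected in this way.

On $A_z$, two of the chosen sites are disconnected but would be connected if $B_h(z)$ were vacant. A path that is pivotal for their connection changes $\mathcal N$. Lemma~\ref{surg},a), \eqref{ES} and a sum over the pairs of chosen sites give
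\[
\P[A_z]\le e^{Ch^\alpha}\sum_{\gamma\cap B_L(z)\ne\emptyset}I_\gamma,\qquad\text{hence}\qquad\sum_{z\in B_r}\P[A_z]\le e^{Ch^\alpha}r^{d-1}.
\]

Choose $x=x_0,\dots,x_j=y$ in $B_g$ with $|x_i-x_{i+1}|\le h$ and $j\le Cg/h\le Ch^\alpha$. By averaging, some $z\in B_{r/2}$ satisfies $\sum_i\P[A_{x_i+z}]\le e^{Ch^\alpha}/r$. By Lemma~\ref{arm}, transfer and Harris' inequality, all the $x_i+z$ are connected to $\partial\Delta$ with probability at least $\exp(-Ch^\alpha\log g)$. Since $h^\alpha\log g=o(g^{\alpha'})$, we obtain
\[
\P[x+z\lr y+z\text{ in }V\cap\Delta]\ge\tfrac12\exp(-Ch^\alpha\log g).
\]
Translate by $-z$ and transfer to $\V^u$.
\end{proof}

\section{Soups of fixed length}\label{S5}

In this section $T\ge2$ is fixed and constants may depend on it.

\begin{prop}\label{fixed}
Suppose that $\theta_r^T(w)$ does not decay exponentially in $r$. Then for every $v<w$ and all large $k$,
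\[
\P[B_k\nlr\infty\text{ in }\V^{T,v}]\le e^{-ck^{d-1}}.
\]
\end{prop}

The proof adapts the exploration of Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST} from Bernoulli percolation to soups.

\begin{proof}
By \cite[Lemma~3.1]{DRT}, inequality \eqref{osss} implies that there is a level above which $\theta_r^T$ decays exponentially and below which $\lim_r\theta_r^T>0$. Hence $V=\V^{T,v'}$ percolates for $v'=(v+w)/2$. By ergodicity, $\P[B_\rho\lr\infty\text{ in }V]\to1$ as $\rho\to\infty$.

Let $\ell=\kappa T+2$, and let $\sigma_z,\sigma'_z,\zeta_z$, $z\in\Z^d$, be independent Bernoulli variables of parameter $\eta$. Let $W_1$ be the union of $V$ and the boxes $B_{3\ell}(z)$ for which $\sigma_z=1$ or $\sigma'_z=1$. Let $W$ be the union of $W_1$ and the boxes $B_{10\ell}(z)$ for which $\zeta_z=1$.

For small $\eta$, the set $W$ is stochastically dominated by $\V^{T,v}$. Indeed, write each Bernoulli variable as a product of independent Bernoulli factors, one for each path meeting its box. Delete a path if one of its factors equals one. Paths are then deleted independently with small probability, and the new vacant set contains $W$.

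It therefore suffices to bound $\P[B_k\nlr\infty\text{ in }W]$. Let $\mathcal K$ be the union of the infinite clusters of $W_1$.

\medskip\noindent\textbf{Claim.} \emph{For $\varepsilon>0$ there is $c(\varepsilon)>0$ with the following property. Let $k$ be large, $t=\lfloor c(\varepsilon)k^{d-1}\rfloor$, and $S\supset B_k$ finite. There is an event of probability at least $(1-\varepsilon)^t$, depending only on the paths avoiding $S$ and on $\sigma,\sigma'$ outside $S$, on which at least $t$ sites of $S$ lie within distance $4\ell$ of $\mathcal K$.}

\medskip
We first deduce the proposition. Let $\mathcal C$ be the union of $B_k$ and the clusters of $W$ meeting it. For finite $\mathcal C_0$, the event $\{\mathcal C=\mathcal C_0\}$ is independent of the event of the Claim for $S=\mathcal C_0^{+(3\ell+1)}$. Put $Y=\mathcal K^{+10\ell}$. Summing over $\mathcal C_0$ gives
\[
(1-\varepsilon)^t\,\P[|\mathcal C|<\infty]\le\P\big[|\mathcal C|<\infty,\ |\mathcal C\cap Y|\ge t/C\big],
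\]
with $C$ independent of $\varepsilon$. If $\mathcal C$ is finite, it is unchanged when $\zeta$ is set to zero on $Y$, and $\zeta$ vanishes on $\mathcal C\cap Y$. Conditioning on $W_1$ and on $\zeta$ outside $Y$ bounds the right-hand side by $(1-\eta)^{t/C}$. A small choice of $\varepsilon$ proves the proposition.

We turn to the Claim. It suffices to prove it with $\mathcal K$ replaced by the set connected to the complement of a large box, and to let that box grow. We grow a set $K$, initially this complement, every site of which is connected to it in $W_1$. All paths and variables $\sigma'$ revealed so far will lie within distance $\ell-1$ of $K$. Let
\[
F=\{z:d(z,K\cup S)\ge\ell\},\quad F_K=F\cap K^{+3\ell},\quad F_S=(F\cap S^{+\ell})\setminus F_K.
\]
On $F$, both $V$ and $\sigma'$ have their unconditioned law. Every site of $F$ with a neighbor outside $F$ belongs to $F_K\cup F_S$.

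Choose $\rho\ge10\ell$ such that $\P[B_\rho\nlr\infty\text{ in }V]\le\varepsilon_1^2$, with $\varepsilon_1$ fixed below. Fix $ck^{d-1}\rho^{1-d}$ parallel lattice half-lines starting in $B_k$, at mutual distance at least $5\rho$. If $|S\cap K^{+4\ell}|\ge t$ we stop. Otherwise we perform the following step.

Discard the half-lines used in earlier steps, and the fewer than $t$ half-lines that pass within distance $\ell$ of $S\cap K^{+4\ell}$. On a remaining half-line, the last site in $S^{+\ell}$ belongs to $F_S$. From there the half-line runs inside $F$ until it reaches $F_K$. For $x$ on this segment, let $Q(x)$ be the component of $x$ in $F\cap B_\rho(x)$.

For $Q\subset F$, let $\overline Q$ be the union of $Q$ and the clusters of $V\cap F$ that meet or neighbor it. Either $Q(x)=B_\rho(x)$, or $Q(x)$ meets $F_K\cup F_S$. In both cases $\overline{Q(x)}$ meets $F_K\cup F_S$ with probability at least $1-\varepsilon_1^2$. By Harris' inequality, it meets one of the two sets with probability at least $1-\varepsilon_1$. This holds for $F_S$ at the start of the segment, and for $F_K$ at its end. So there are consecutive sites $x,x'$ such that, for $Q=Q(x)\cup Q(x')$, the set $\overline Q$ meets each of $F_S$ and $F_K$ with probability at least $1-\varepsilon_1$.

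Reveal $\sigma$ on the sets $Q$ of $m$ such half-lines. If $m=m(\rho,\varepsilon)$ is large, then with probability at least $1-\varepsilon/4$ one of them has $\sigma\equiv1$. Select it and reveal $\overline Q$.

If $Q$ meets $F_K$, then $Q$ is already joined to $K$ in $W_1$. Otherwise, let $Y'$ be the set of sites of $F_K$ that neighbor the cluster of $Q$ grown in $F\setminus F_K$. Since $\mu(0)>0$, each site is covered by its constant path with a probability $c_1>0$, independently. The constant paths on $F_K$ do not affect $Y'$. Thus $\E[c_1^{|Y'|}]\le\varepsilon_1$. Some $z\in Y'$ has $\sigma'_z=1$, which joins $Q$ to $K$, except with probability at most
\[
(1-\eta)^{m'}+\varepsilon_1c_1^{-m'}\qquad\text{for any }m'\ge1.
\]
Choose $m'$ and then $\varepsilon_1$. With conditional probability at least $1-\varepsilon$, the set $\overline Q$ is then joined to $K$ and meets $F_S$. In that case we add $\overline Q$ to $K$, which increases $|S\cap K^{+\ell}|$.

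At most $t$ successful steps are needed. They use or discard at most $(m+1)t$ half-lines, which is possible if $c(\varepsilon)$ is small. The Claim follows.
\end{proof}

\section{Interpolation}\label{S6}

Let $\varepsilon=c_0/10$. The aim of this section is the following disconnection estimate.

\begin{prop}\label{disc}
If $u<u_{**}$, there are arbitrarily large $k$ such that
\[
\P\big[B_k\nlr\partial B_{\exp(k^{\varepsilon/2})}\text{ in }\V^u\big]<\exp(-k^\varepsilon).
\]
\end{prop}

Suppose that this fails at a level $u_1<u_{**}$. Fix $u_2\in(u_1,u_{**})$ and a compact interval $I\subset(u_1,u_2)$. We write $E=\{B_k\lr\partial B_R\}$, where $0\le k\le R/2$.

\begin{lem}\label{interp}
Let $T$ be large, $\delta=T^{-c_0}$, and $(n,n')$ as in Proposition~\ref{local}. For $v\in I$ and $R\ge8\exp(T^{3\varepsilon})$,
\[
\P[E\text{ in }\V^{n',v+C\delta}]\le\P[E\text{ in }\V^{n,v}].
\]
\end{lem}

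\begin{proof}
For $x\in T^2\Z^d$, let $f_x(y)=\prod_i(1-|y_i-x_i|/T^2)_+$. These functions sum to one. Put
\[
B=B_{3T^2}(x),\qquad\Lambda=B_{\exp(T^{3\varepsilon})}(x),\qquad s=\exp(-T^{8\varepsilon}).
\]
Let $m$ be a large constant, depending on $I$. Start from the intensity of $\J^{n',v+(5^dm+3)\delta}$, and make $m$ rounds. In each round, perform the following two operations for every $x$ in turn.
\begin{itemize}
\item[1)] With $f=(v+\delta)f_x/m$ and $f'$ as in Proposition~\ref{local}, subtract the intensity of $\J^{n',f'}$ and add that of $\J^{n,f}$.
\item[2)] Multiply the intensity of all paths meeting $\Lambda$ by $1-s$.
\end{itemize}
Each path is affected by 2) at most $CmT|\Lambda|$ times, and so loses a fraction $o(\delta)$ of its intensity. The subtractions total at most $v+\delta+5^dm\delta$, so all intensities stay non-negative. The final intensity is at least that of $\J^{n,v}$. It remains to show that no step decreases the probability of $E$. Only the finitely many steps for which $B$ meets $B_R$ need to be checked.

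At every stage, the intensity lies between those of two homogeneous soups of the form $\J^{n,w}\cup\J^{n',w'}$, with $|w+w'-v|\le C/m+Cm\delta$. For large $m$ and then large $T$, these total levels lie in a compact subset of $(u_1,u_2)$. Apply Proposition~\ref{coup} to each of the two lengths. By Proposition~\ref{glue} at level $u_2$, and by our assumption at level $u_1$, both hypotheses of Lemma~\ref{surg} hold with $\tau=q=\exp(-T^{3\varepsilon})$. Note that $\Lambda$ cannot meet both $B_k$ and $\partial B_R$.

Condition on the paths avoiding $\Lambda$, and let $p,p^\pm$ be as in Lemma~\ref{surg} for the soup obtained after 1). Then
\[
p^+-p^-\le\min(p^+,1-p^-)\le\exp(T^{4\varepsilon})\,p(1-p).
\]
The two soups exchanged in 1) lie in $B$. Couple them by Proposition~\ref{local}, independently of the rest of the soup. The conditional probability of $E$ before 1) is then at most
\[
p+Ce^{-T^{10\varepsilon}}(p^+-p^-)\le p+sp(1-p).
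\]
By \eqref{thin}, this is at most the conditional probability of $E$ after 2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{disc}]
Let $w=(u_1+u_2)/2$, $\delta_0=(u_2-u_1)/20$ and $I=[w-5\delta_0,w+5\delta_0]$. Fix a large $T_0$. Starting from $T_0$, iterate $T\mapsto2T+b$, and separately $T\mapsto2T-2b$, for as long as Lemma~\ref{interp} applies. The changes of level sum to less than $\delta_0/2$. The final length is at least $c(\log R)^{1/(3\varepsilon)}$, so Proposition~\ref{coup} applies to it on $B_R$ with error at most $e^{-(\log R)^2}$. For large $R$ and $v\in[w-3\delta_0,w]$ we obtain
\begin{equation}\label{comp}
\P[E\text{ in }\V^{v+\delta_0}]-e^{-(\log R)^2}\le\P[E\text{ in }\V^{T_0,v}]\le\P[E\text{ in }\V^{v-\delta_0}]+e^{-(\log R)^2}.
\end{equation}

Take $k=0$ and $v=w$ in the first inequality. By Lemma~\ref{arm}, $\theta_R^{T_0}(w)$ does not decay exponentially. So Proposition~\ref{fixed} applies at level $v=w-2\delta_0$. The second inequality, with $R=e^k$, then gives
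\[
\P[B_k\nlr\partial B_{e^k}\text{ in }\V^{w-3\delta_0}]\le Ce^{-ck^2}.
\]
Since $u_1<w-3\delta_0$, this contradicts the assumption on $u_1$.
\end{proof}

\section{Local uniqueness}\label{S7}

Recall that $\beta=1/(40d)$, and set $a_1=2/\beta$ and $a_0=4a_1^2+d+1$. For given $R$, put $L=R^\beta$ and $T=\lceil L\rceil$. Call $(k,R)$ \emph{good at level $u$} if $3k\le L$ and
\begin{equation}\label{good}
\min_{x,y\in B_{3k}}\P[x\lr y\text{ in }\V^u\cap B_L]\ge\frac1L,\qquad
\eta:=\P[B_k\nlr\partial B_{10R}\text{ in }\V^u]\le R^{-a_0}.
\end{equation}
By Propositions~\ref{glue} and~\ref{disc}, every $u<u_{**}$ has good pairs with arbitrarily large $R=\frac1{10}\exp(k^{\varepsilon/2})$.

\subsection{Merging clusters}

Let $(k,R)$ be good at level $u$, with $R$ large. We round $R$ to a multiple of $k$, which is harmless. Let $V=\V^{T,w}$ with $w\le u-T^{-c_0}$. By transfer, $V$ satisfies \eqref{good} with the bounds $1/(2L)$ and $\eta+Ce^{-R^c}$.

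The boxes $B_k(z)$, $z\in k\Z^d$, are called \emph{cells}. Form $W$ by adding to $V$ each box $B_{2k}(z)$, $z\in k\Z^d$, independently with probability $s=R^{-1/4}$.

\begin{lem}\label{noise}
Let $\Delta$ be a box, and keep only the added boxes for which $B_L(z)\subset\Delta$. For all sets $A,A'$,
\[
\P[A\lr A'\text{ in }W\cap\Delta]\le\P\big[A\lr A'\text{ in }\V^{T,w(1-R^{-1/8})}\cap\Delta\big].
\]
\end{lem}

\begin{proof}
Remove the added boxes one at a time. For the box at $z$, condition on the other added boxes and on the paths avoiding $B_L(z)$. By Lemma~\ref{surg},a), its possible presence raises the conditional probability $p$ by at most $CsL^{2d+1}p(1-p)$. By \eqref{thin}, we gain at least as much by thinning the paths meeting $B_L(z)$ by the fraction $CsL^{2d+1}$. Thinning preserves the hypothesis of Lemma~\ref{surg},a). Each path is thinned at most $CTL^d$ times, and $CsL^{3d+2}\le R^{-1/8}$.
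\end{proof}

Call a cluster of $V\cap B_{4R}$ \emph{crossing} if it meets $B_{3R}$ and $\partial B_{4R}$. Let $\mathcal G$ be the event that
\begin{itemize}
\item every cell $B_k(z)$ with $z\in B_{3R}$ is connected in $V$ to $\partial B_{10R}(z)$, and
\item all crossing clusters meeting $B_{2R}$ are connected in $W\cap B_{4R}$.
\end{itemize}

\begin{lem}\label{BT}
$\P[\mathcal G^c]\le CR^d\eta+Ce^{-R^c}$.
\end{lem}

\begin{proof}
We follow \cite{BT}. Condition on a set $V$ for which the first requirement holds. Add the boxes in $n=\lceil C\log R\rceil$ independent rounds, each with probability $s/n$, and put $r_i=3R-iR/n$. After round $i$, group the crossing clusters that meet $B_{r_i}$ into classes, according to connectivity in the current configuration in $B_{4R}$. Let $n_i$ be the number of classes, so that $n_0\le CR^d$.

Suppose that at least two of these classes contain a crossing cluster meeting $B_{r_{i+1}}$, and fix one such class. There are at least $cR/(nk)$ shells $\{z\in k\Z^d:|z|=jk\}$ whose cells lie between the radii $r_{i+1}$ and $r_i$. Each shell is connected in $k\Z^d$. All its cells meet some class, some cell meets the fixed class, and some cell meets another class. So the shell contains a $z$ for which $B_{2k}(z)$ meets both the fixed class and a different one.

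The fixed class therefore merges with another one in round $i+1$, except with probability $\exp(-csR/(n^2k))\le e^{-\sqrt R}$. By a union bound over classes and rounds, $n_{i+1}\le\max(1,n_i/2)$ for all $i$, except with probability $Ce^{-R^c}$. Then $n_n=1$.
\end{proof}

\subsection{From one scale to all scales}

\begin{prop}\label{all}
If $u<u_{**}$, then for all large $k$,
\begin{equation}\label{allk}
\min_{x,y\in B_{3k}}\P[x\lr y\text{ in }\V^u\cap B_{5k}]\ge\frac1k,\qquad\P[B_k\nlr\partial B_{10k^{a_1}}\text{ in }\V^u]\le e^{-k^c}.
\end{equation}
\end{prop}

\begin{proof}
Let $(k,R)$ be good at a level $u'\le u_2$, where $u_2<u_{**}$ is fixed, and let $R$ be large. We show that \eqref{allk} holds at level $u'-R^{-c}$ for all $k'\in[R^2,R^{4a_1}]$.

Call $y\in R\Z^d$ good if the translate of $\mathcal G$ by $y$ occurs. This fails with probability at most $CR^{d-a_0}$, and these events are independent at distance $40R$. If two neighbors in $R\Z^d$ are good, their distinguished clusters of $W$ intersect.

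There are at least $ck'/R$ straight lines in $R\Z^d$, at mutual distance at least $40R$, leading from $B_{k'/2}$ to distance $11k'^{a_1}$. By the choice of $a_0$, each consists of good sites with probability at least $1/2$. Hence $B_{k'}\lr\partial B_{10k'^{a_1}}$ in $W$, except with probability $e^{-c\sqrt{k'}}$.

Next let $x,y\in B_{3k'}$. By Lemma~\ref{arm}, transfer and Harris' inequality, both are $10R$-large in $V$ with probability at least $(\log R)^{-C}$. A fixed shortest path in $R\Z^d$ between the sites nearest to $x$ and $y$ is entirely good, except with probability $Ck'R^{d-a_0}\le R^{-1}$. So $x\lr y$ in $W\cap B_{4k'}$ with probability at least $\frac12(\log R)^{-C}$.

Lemma~\ref{noise} and Proposition~\ref{coup} transfer both estimates to the interlacements, which proves the assertion. In particular $(R^2,R^{2a_1})$ is good at level $u'-R^{-c}$, and we can iterate. The intervals $[R^2,R^{4a_1}]$ obtained in this way cover all large $k'$. If we start at a level $u_2\in(u,u_{**})$ with a large $R$, the total loss of level is less than $u_2-u$.
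\end{proof}

\subsection{Proof of Proposition~\ref{super}}

Let $R$ be large, $k=\lceil R^{1/a_1}\rceil$ and $\Delta=B_{5R}$. Write $V^w=\V^{T,w}$. By Proposition~\ref{all}, the pair $(k,R)$ is good at a level slightly above $u$, with $\eta\le e^{-R^c}$. This already gives the bound for $\mathcal D_R$.

Say that a set $A$ \emph{spreads at level $w$} if it is connected in $V^w\cap\Delta$ to every cell centered in $B_{3R/2}$. By Lemmas~\ref{BT} and~\ref{noise}, each such cell spreads at level $u$, except with probability $Ce^{-R^c}$.

Fix $x\in B_R$. We treat two cases together.
\begin{itemize}
\item[(1)] $A$ is a cell centered in $B_{3R/2}$, and $F$ is the sure event.
\item[(2)] $A=\{y\}$ with $y\in B_R$ and $|x-y|\ge R/10$, and $F$ is the event that $y$ is $(R/100)$-large in $V^u$.
\end{itemize}
Suppose that $w_0\in(v,u]$ satisfies $\P[F,\ A\text{ does not spread at level }w_0]\le\eta'$. Define
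\[
f(\rho,w)=\P\big[F,\ x\text{ is $\rho$-large in }V^u,\ x\nlr A\text{ in }V^w\cap\Delta\big],
\]
which is non-decreasing in $w$. We claim that for $w\in[v,w_0]$ and $\rho+\sqrt R\le R/100$,
\begin{equation}\label{diff}
f(\rho+\sqrt R,w)\le\eta'+R^{-1/4}\,\partial_wf(\rho,w).
\end{equation}

Let $F_\rho$ be the intersection of $F$ with the event that $x$ is $\rho$-large in $V^u$. Let $\mathcal Z$ be the set of $z\in k\Z^d\cap B_{\rho+\sqrt R}(x)$ for which $B_{L+\kappa T}(z)$ is disjoint from $B_\rho(x)$. For $z\in\mathcal Z$, let $C_z$ be the event that, in $V^w\cap\Delta$, both $x$ and $A$ are connected to $B_k(z)$ but not to each other.

The event $F_\rho$ is determined by the paths avoiding $B_L(z)$. So Lemma~\ref{surg},a) and \eqref{ES} give
\[
\P[F_\rho\cap C_z]\le CL^{2d+1}\sum_{\gamma\cap B_L(z)\ne\emptyset}p_\gamma(1-p_\gamma)\,\P\big[F_\rho,\ \gamma\text{ is pivotal for }\{x\lr A\text{ in }V^w\cap\Delta\}\big].
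\]
Each path appears for at most $CTL^d$ values of $z$, and none of these paths affects $F_\rho$. By Russo's formula,
\[
\sum_{z\in\mathcal Z}\P[F_\rho\cap C_z]\le CL^{3d+2}\,\partial_wf(\rho,w).
\]
On the event defining $f(\rho+\sqrt R,w)$, the cluster of $x$ in $V^u\subset V^w$ meets at least $c\sqrt R/k$ cells centered in $\mathcal Z$. If $A$ spreads, $C_z$ occurs for all of them. Since $CkL^{3d+2}R^{-1/2}\le R^{-1/4}$, this proves \eqref{diff}.

Integrating \eqref{diff} over an interval of length $2R^{-1/4}$ gives
\[
f(\rho+\sqrt R,\,w-2R^{-1/4})\le\eta'+\tfrac12f(\rho,w).
\]
After $\lceil R^{1/8}\rceil$ iterations starting from $(1,w_0)$, we get
\begin{equation}\label{end}
f(R/100,\,w_0-3R^{-1/8})\le2\eta'+2^{-R^{1/8}}.
\end{equation}

Apply \eqref{end} in case (1), with $w_0=u$, and take a union bound over $x$ and $A$. Except with probability $Ce^{-R^c}$, every site of $B_R$ that is $(R/100)$-large in $V^u$ then spreads at level $(u+v)/2$. This is the hypothesis of case (2), with $w_0=(u+v)/2$.

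A second application shows that, except with probability $Ce^{-R^c}$, any two such sites at distance at least $R/10$ are connected in $V^v\cap\Delta$. On $\mathcal D_R(V^u)$, two such sites that are closer to each other are both at distance at least $R/10$ from a third one. Hence $\mathcal U_R(V^u,V^v)$ occurs with probability at least $1-Ce^{-R^c}$. \qed

\end{document}
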